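\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\der}[2]{\frac{\dd #1}{\dd #2}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\js}{\langle s\rangle}

\title{2D point vortex dynamics in bounded domains: the set of collisions can have full Hausdorff dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

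\begin{document}
\maketitle

\begin{abstract}
In a bounded planar domain, the initial positions for which the point vortex system blows up in finite time form a set of Lebesgue measure zero. We prove that this cannot be improved to any bound on the dimension. For a non-empty open set of masses of six vortices, in every bounded domain with $C^{2,\alpha}$ boundary and in the presence of any number of other vortices, the initial positions leading to a collision have the Hausdorff dimension of the whole phase space. The same holds in the plane with at least seven vortices. We first show that a return map of the four-vortex problem is close to the standard map. We then use its hyperbolic sets to drive these four vortices, together with two others, to a collision.
\end{abstract}

\section{Introduction}

The vorticity $\omega$ of an ideal fluid filling a planar domain $\Omega$ is transported by the velocity $u$:
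\begin{equation*}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad \nabla\cdot u=0,\qquad \operatorname{curl}u=\omega,\qquad u\cdot n_\Omega=0\ \text{ on }\partial\Omega .
\end{equation*}
The point vortex system describes the limit in which $\omega$ concentrates on $N$ points $x_i$, with non-zero masses $a_i$, see \cite{MP93}. Let $\Omega$ be bounded and connected, with $C^{2,\alpha}$ boundary. We write its Green's function as $G_\Omega(x,y)=\frac1{2\pi}\ln|x-y|+\gamma_\Omega(x,y)$. To each hole of $\Omega$ we attach its harmonic measure $w_l$ and a constant circulation $\xi_l$. With $X=(x_1,\dots,x_N)$, the system is
\begin{equation}\label{PV}
\der{x_i}{t}=\sum_{j\ne i}\frac{a_j}{2\pi}\frac{(x_i-x_j)^\perp}{|x_i-x_j|^2}+\nabla_x^\perp\Psi(x_i;X),
\end{equation}
where
\begin{equation*}
\Psi(x;X)=\sum_j a_j\gamma_\Omega(x,x_j)+\sum_l\Big(\xi_l+\sum_j a_jw_l(x_j)\Big)w_l(x).
\end{equation*}
For $\Omega=\R^2$ one takes $\Psi=0$. Let $\Gamma\subset\Omega^N$ be the set of configurations of distinct points, and let $\tau(X)$ be the lifespan of the solution starting from $X\in\Gamma$.

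This lifespan can be finite, as Gr\"obli \cite{Grobli} found for three vortices. However, blow-up is improbable. This was proved on the torus in \cite{DP}, in the disk in \cite{MP84}, and in the plane, under conditions on the partial sums of the masses, in \cite{MP94,GC}. For general domains the result is due to Donati.

\begin{theo}[\cite{Donati}]\label{theoDonati}
In a bounded domain with $C^{2,\alpha}$ boundary, for all masses and circulations, the set $\{X\in\Gamma,\ \tau(X)<\infty\}$ has Lebesgue measure zero.
\end{theo}

The proof rests on Liouville's theorem and says nothing about the geometry of the exceptional set. The classical examples suggest that this set is very thin. Three vortices in the plane can only meet if the conserved quantity $\sum_{i<j}a_ia_j|x_i-x_j|^2$ vanishes, so their initial positions lie on a hypersurface. The self-similar collapses of more vortices \cite{NS} also satisfy algebraic constraints. Gr\"obli's collapse has been continued to bounded domains and to surfaces \cite{GP,DKK,Yang}, and further results on collisions and near-collisions are in \cite{DGC,DGCI,GS}. One could therefore expect that collisions always have codimension at least one, and that Theorem \ref{theoDonati} is the shadow of a much stronger statement. We show that this is not so.

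For $T>0$, let $\mathcal C_T$ be the set of $X\in\Gamma$ such that $\tau(X)<T$ and such that, as $t\to\tau(X)$, the vortices $x_1,\dots,x_6$ converge to the same point of $\Omega$, while the others converge to distinct other points of $\Omega$.

\begin{theo}\label{main}
There exists a non-empty open set $\mathcal A\subset\R^6$ with the following property. Let $\Omega$ be a bounded domain with $C^{2,\alpha}$ boundary and $N\ge6$, or let $\Omega=\R^2$ and $N\ge7$. Let $(a_1,\dots,a_6)\in\mathcal A$, the other masses and the circulations being arbitrary. Then for every $T>0$,
\begin{equation*}
\dim_H\mathcal C_T=2N .
\end{equation*}
\end{theo}

So Theorem \ref{theoDonati} is optimal in the scale of Hausdorff measures, in every domain to which it applies. In particular the collisions cannot be covered by countably many hypersurfaces. As $\mathcal A$ is open, this is not caused by a relation between the masses. To our knowledge, no lower bound greater than $2N-1$ was known. The set $\mathcal A$ that we obtain is small, and we do not know what happens for $N\le5$.

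Let us describe the collisions. Four \emph{inner} vortices form a cluster of size $r$. Two of them rotate around each other. The other two form a slightly unbalanced dipole, which travels on a large circle and passes by the first two once per revolution. This motion is chaotic. Two light \emph{outer} vortices turn around the cluster at a distance $D\gg r$, and feel it through its quadrupole moment. By selecting the itinerary of the chaotic motion, we can use this moment as a control. It allows us to make $r$ and $D$ vanish in finite time. It also allows us to satisfy the one constraint of a collision, namely that the moment of inertia of the six vortices tends to zero. This is possible because the strain created by the boundary, or by the other vortices, breaks the conservation of that moment. Finally, the selection only concerns an arbitrarily small proportion of the itinerary, so it costs arbitrarily little dimension.

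Several ideas come from elsewhere. Hyperbolic sets of almost full dimension are provided by a theorem of Gorodetski \cite{Gor}, which builds on work of Duarte \cite{Duarte}. Gorodetski and Kaloshin \cite{GK} used such sets to study the dimension of oscillatory motions in celestial mechanics. The transfer of energy by a choice of itinerary is Mather's acceleration mechanism, see \cite{BT,DLS,GT}. Our feedback rule is Blackwell's \cite{Blackwell}, and the chaotic scattering of vortex dipoles was studied in \cite{EA}.

In Section \ref{secInner} we study the inner vortices alone. In Section \ref{secSix} we add the outer vortices and the domain, and we choose the masses. Section \ref{secEnd} contains the selection of the itineraries and the computation of the dimension.

\section{Four vortices and the standard map}\label{secInner}

{\small
List of notations:
\begin{itemize}
\item we identify $\R^2$ with $\C$ and write $z_j$ for $x_j$;
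\item time is divided by $2\pi$, so that in the plane $\dot z_j=i\sum_{l\ne j}a_l/(\bar z_j-\bar z_l)$;
\item the indices ``in'' and ``out'' refer to the inner and outer systems;
\item $\js=1+|s|$, and $f\asymp g$ means that $f/g$ is bounded above and below by positive constants;
\item $C$ and $c$ are positive constants that may change between occurrences.
\end{itemize}}

\subsection{Jacobi coordinates}

For a group of vortices of total mass $a\neq0$ and center $z_c=a^{-1}\sum a_jz_j$, we set
\begin{equation*}
\cH=\sum_{j<l}a_ja_l\ln|z_j-z_l|^2,\qquad L=\sum a_j|z_j-z_c|^2,\qquad Q=\sum a_j(z_j-z_c)^2 .
\end{equation*}
If the group is alone in the plane, then $a_j\dot z_j=i\partial_{\bar z_j}\cH$, and $\cH$ and $L$ are conserved. A dilation of ratio $r$ adds $(\sum_{j<l}a_ja_l)\ln r^2$ to $\cH$. Far from a group of size $r$,
\begin{equation}\label{multipole}
\sum a_j\ln|z-z_j|^2=a\ln|z-z_c|^2-\re\frac{Q}{(z-z_c)^2}+O\Big(\frac{r^3}{|z-z_c|^3}\Big),
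\end{equation}
and this expansion can be differentiated.

Jacobi coordinates are obtained by joining subgroups two at a time. To two subgroups of masses $a'$ and $a''$ we associate the vector $\zeta_j$ between their centers and the signed action $J_j=\frac{a'a''}{a'+a''}|\zeta_j|^2$. Then
\begin{equation*}
L=\sum J_j,\qquad Q=\sum J_je^{2i\arg\zeta_j},\qquad \der{\arg\zeta_j}{t}=\frac{\partial\cH}{\partial J_j},\qquad \der{J_j}{t}=-\frac{\partial\cH}{\partial\arg\zeta_j}.
\end{equation*}
We define the Poisson bracket so that these equations read $\dot f=\{f,\cH\}$.

\subsection{The standard map}

The standard map of $\R^2$ is $\Phi_K(\phi,I)=(\phi+I+K\sin\phi,\ I+K\sin\phi)$. Its orbits are the solutions of
\begin{equation}\label{recurrence}
\phi_{n+1}-2\phi_n+\phi_{n-1}=K\sin\phi_n .
\end{equation}
The following facts are classical \cite{AA,Duarte}. We prove them because we need them in $\R^2$ and not on the torus.

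\begin{lemme}\label{lemmeStandard}
There exists $K_0>0$ such that:
\begin{enumerate}
\item[(i)] $\Phi_{K_0}$ has a compact hyperbolic set conjugate to the full shift on two symbols, whose fixed points are $(0,0)$ and $(\pi,0)$;
\item[(ii)] at $K=K_0$, the family $\Phi_K$ unfolds generically a quadratic homoclinic tangency of $(0,0)$.
\end{enumerate}
\end{lemme}
\begin{proof}
Let $K$ be large and $(\omega_n)\in\{0,\pi\}^\Z$. Inverting the sine near $\omega_n$ turns \eqref{recurrence} into a fixed point problem for a contraction on $\{\sup|\phi_n-\omega_n|\le1/2\}$. Its solutions satisfy $|2+K\cos\phi_n|\ge K/2$, so they form a hyperbolic set. This gives (i) for all large $K$.

Now let $j$ be a large integer, $|K-4\pi j|\le10$ and $\phi_0\in[-2\pi j,-2\pi j+\pi]$. The equations $\phi_n=\arcsin((\phi_{n+1}-2\phi_n+\phi_{n-1})/K)$, $n\ge1$, define a contraction on the sequences of $[-1,1]$ that tend to zero, because the argument of the arcsine is at most $0.6$ in absolute value. Let $\phi_1=g(\phi_0,K)$ be the first term of the solution. Then $|g|\le1$, and the first and second derivatives of $g$ are $O(1/K)$.

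The curve $\phi_1=g(\phi_0,K)$ lies in the stable manifold of $(0,0)$. By symmetry, the curve $\phi_{-1}=g(\phi_0,K)$ lies in the unstable one. In the coordinates $(\phi_0,\phi_1)$, the vertical distance between them is $K\sin\phi_0+2\phi_0-2g$. This function has a non-degenerate maximum at $\phi_0=-2\pi j+\pi/2+O(1/K)$. The maximum equals $K-4\pi j+\pi-2g+O(1/K)$, and its derivative in $K$ is $1+O(1/K)$. It therefore vanishes transversally at some $K_0$, which proves (ii).
\end{proof}

We fix $K_0$, and a large open disk $\mathcal O\subset\R^2$ containing the set of (i), and the orbit and the arcs of invariant manifolds used in (ii).

\subsection{The return map}

Consider four vortices alone in the plane, with $a_1,a_2,a_3>0>a_4$. We set
\begin{equation*}
A=a_1+a_2,\quad \kappa=a_1a_2,\quad b=a_3+a_4,\quad B=-a_3a_4,\quad B'=B-Ab ,
\end{equation*}
so that $\kappa_\inn:=\sum_{j<l\le4}a_ja_l=\kappa-B'$. We assume that $(a_1,a_2,B)$ stays in a compact set on which $B>\kappa$, and that $b>0$ is small. All estimates in this section are uniform on that compact set.

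Let $\zeta_1=z_1-z_2$ and $\zeta_2=z_3-z_4$, and let $\zeta_3$ go from the center of $\{z_1,z_2\}$ to the center of $\{z_3,z_4\}$. The angles
\begin{equation*}
\theta=\arg\zeta_1-\Theta,\qquad\psi=\arg\zeta_2-\Theta,\qquad\Theta=\arg\zeta_3
\end{equation*}
are conjugate to $J=J_1$, to $J_2$ and to $L_\inn=J_1+J_2+J_3$ respectively. The section $\psi=\pi$ corresponds to the dipole being farthest from the pair. Let $\nu_1=1-2B$.

\begin{prop}\label{propReturn}
For small $b$ there exist $\mu\asymp b^{1/6}$, an energy $E_\inn$ and a function $v=(\phi,I)$ of $(\theta,J)$, affine and invertible, with the following properties. Let $\nu$ belong to a fixed neighborhood of $\nu_1$. On $\{\cH_\inn=E_\inn,\ L_\inn=\nu\}$ and for $v\in\mathcal O$, the first return map to the section $\psi=\pi$ is well defined and lifts to
\begin{equation*}
(v,\Theta)\mapsto(F_\nu(v),\Theta+\varphi_\nu(v)).
\end{equation*}
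Between two returns, $\int Q_\inn\,\dd t=q_\nu(v)e^{2i\Theta}$. The map $F_\nu$ preserves area and is analytic in $(v,\nu)$. As $b\to0$, with all derivatives in $(v,\nu)$,
\begin{gather*}
F_\nu-\Phi_{K(\nu)}\to0,\qquad K(\nu)=K_0e^{\kappa(\nu-\nu_1)/B},\\
\varphi_\nu=\bar\varphi(\nu)-\mu^4\big(c(\nu)\cos\phi+o(1)\big),\qquad q_\nu=\bar q(\nu)\big(1+O(\mu^4)\big),
\end{gather*}
where $c(\nu)\asymp1$, $\bar\varphi(\nu)\to0$ and $\bar q(\nu)\ne0$.
\end{prop}

\begin{proof}
\emph{Step 1: the energy.} Let $\sigma=\kappa/B'<1$ and $c_1=4\pi B\sigma(\sigma-1)<0$. We define $c_0$, $\mu$ and $\eta$ by
\begin{equation}\label{params}
16\pi\kappa^2B^{-1}e^{-2\kappa}|c_1|c_0=K_0,\qquad\mu=(c_0b)^{1/6},\qquad\eta=b/\mu^2=\mu^4/c_0 .
\end{equation}
We write $|\zeta_2|^2=\mu^2U$, so that $J_2=-BU/\eta$, and $\psi=\eta s$ with $|s|\le\pi/\eta$. Put the origin at the center of the pair and rotate by $-\Theta$. Since $J_3=\nu-J+BU/\eta$, the vortices $3$ and $4$ are located at $\mu^{-1}\sqrt{BU}\,W_3$ and $\mu^{-1}\sqrt{BU}\,W_4$, where
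\begin{equation*}
W_4=\frac1\eta\left[\sqrt{\Big(1+\frac bA\Big)\Big(1+\eta\frac{\nu-J}{BU}\Big)}-\frac{a_3}{\sqrt B}e^{i\eta s}\right],\qquad W_3=W_4+\frac{\mu^2}{\sqrt B}e^{i\eta s}.
\end{equation*}
Let $\Psi_1$ be the sum of the last two terms of \eqref{multipole} for the pair, whose quadrupole moment in this frame is $Je^{2i\theta}$. For a suitable constant $E_\inn$,
\begin{equation}\label{energyInner}
\cH_\inn-E_\inn=\kappa\ln J-B'\ln U+V_0+V_1,
\end{equation}
with
\begin{equation*}
V_0=A\big(b\ln|W_4|^2+a_3\ln|W_3/W_4|^2\big),\qquad V_1=b\Psi_1(z_4)+a_3\big(\Psi_1(z_3)-\Psi_1(z_4)\big).
\end{equation*}

\emph{Step 2: size of the interaction.} We keep $s$ real. We let $(J,U,\nu)$ vary in a small fixed complex neighborhood of $(1,1,\nu_1)$, and $\theta$ in a strip $|\im\theta|\le R$. The functions above extend holomorphically, complex conjugation being interpreted as the replacement of $i$ by $-i$ in the formulas. The number $h=(J-\nu)/(2BU)$ is close to $1$. As $a_3=\sqrt B+O(b)$,
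\begin{equation*}
W_4=\frac{1-e^{i\eta s}}{\eta}-h+O(\mu^2).
\end{equation*}
Hence $|W_4|\asymp\js$, and $W_4\to-(h+is)$ for bounded $s$. Since $b=\mu^2\eta\le C\mu^2/\js$, we obtain
\begin{equation}\label{boundsV}
|V_0|\le C\mu^2|\ln\mu|\,\js^{-1},\qquad|V_1|\le C\mu^4\js^{-3},
\end{equation}
and, locally uniformly in $s$,
\begin{equation}\label{limitV}
\mu^{-4}V_1\longrightarrow-\frac{2J}{BU}\re\frac{e^{2i\theta}}{(h+is)^3}.
\end{equation}
By Cauchy's inequalities, the same holds for the derivatives in $(J,U,\nu,\theta)$ on smaller domains. The integral of the first bound in \eqref{boundsV} over $|s|\le\pi/\eta$ is $O(\mu^2\ln^2\mu)$, which tends to $0$.

\emph{Step 3: reduction.} By \eqref{energyInner}, the relation $\cH_\inn=E_\inn$ reads $U=J^\sigma\exp((V_0+V_1)/B')$. The contraction principle gives a solution $U(s,\theta,J,\nu)$. Let $U_0(s,J,\nu)$ be the solution obtained when $V_1$ is dropped. Then
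\begin{equation*}
U_0=J^\sigma+O\big(\mu^2|\ln\mu|\js^{-1}\big),\qquad U-U_0=\big(J^\sigma/B+o(1)\big)V_1 .
\end{equation*}
With $s$ as time variable, Hamilton's equations become
\begin{equation}\label{reduced}
\der\theta s=B\partial_JU,\quad\der Js=-B\partial_\theta U,\quad\der\Theta s=B\partial_\nu U,\quad\der ts=\frac{B}{B'/U-\partial_U(V_0+V_1)} .
\end{equation}
The return map is the flow from $s=-\pi/\eta$ to $s=\pi/\eta$, so it preserves $\dd\theta\wedge\dd J$.

\emph{Step 4: the limit of $F_\nu$.} Choose $J_0=1+O(\eta)$ such that $\varpi:=B\sigma J_0^{\sigma-1}$ belongs to $2\eta\Z$. Note that $\varpi=\kappa+o(1)$. We set
\begin{equation*}
J=J_0+\eta I/c_1,\qquad\tilde\phi=2(\theta-\varpi s),
\end{equation*}
and $\phi=\tilde\phi+I/2$ at $s=\pm\pi/\eta$. At these two times $\varpi s\in2\pi\Z$, so the same coordinates are used at both ends. As long as $|I|\le R$ and $|\im\theta|\le R$,
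\begin{equation*}
\der{\tilde\phi}s=\frac{\eta I}{2\pi}+O\big(\eta^2+\mu^2|\ln\mu|\js^{-1}\big),\qquad\der Is=-\frac{c_1B}{\eta}\partial_\theta(U-U_0)=O(\js^{-3}).
\end{equation*}
Let $I_\pm=I(\pm\pi/\eta)$. For $\pm s\ge0$ we get
\begin{equation*}
I(s)=I_\pm+O(\js^{-2}),\qquad\tilde\phi(s)=\tilde\phi(0)+\frac{\eta s}{2\pi}I_\pm+o(1).
\end{equation*}
Thus $\tilde\phi(0)=\phi+o(1)$, where $\phi$ is the initial value, and the final value is $\phi+I_++o(1)$. For bounded $s$ we have $2\theta=2\kappa s+\phi+o(1)$.

From now on $h=(1-\nu)/(2B)$. The identity $(h+is)^{-3}=\frac12\int_0^\infty\xi^2e^{-\xi(h+is)}\dd\xi$ and Fourier inversion give
\begin{equation*}
M(\phi,\nu):=-\frac2B\int_\R\re\frac{e^{i(2\kappa s+\phi)}}{(h+is)^3}\,\dd s=-\frac{8\pi\kappa^2}{B}e^{-2\kappa h}\cos\phi .
\end{equation*}
By \eqref{params}, \eqref{limitV} and dominated convergence,
\begin{equation*}
I_+-I_-=-2c_1c_0\,\partial_\phi M+o(1)=K(\nu)\sin\phi+o(1).
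\end{equation*}
The same argument applies up to any intermediate time, and gives limiting bounds on $I$ and $\im\theta$ that depend on the initial point but not on $R$. Taking $R$ larger than these bounds, the solution exists on the whole interval for small $b$. This holds uniformly for $(v,\nu)$ in a fixed complex neighborhood of the real domain. Therefore $F_\nu-\Phi_{K(\nu)}\to0$ with all derivatives.

\emph{Step 5: the functions $\varphi_\nu$ and $q_\nu$.} Let $\bar\varphi(\nu)=B\int\partial_\nu U_0(s,J_0,\nu)\,\dd s$, which is $O(\mu^2\ln^2\mu)$. Replacing $J_0$ by $J(s)=J_0+O(\eta)$ changes this integral by $o(\mu^4)$. So \eqref{reduced} gives $\varphi_\nu=\bar\varphi+\mu^4(\partial_\nu M+o(1))$, and $\partial_\nu M=\kappa M/B$ has the announced form.

Next, $\eta Q_\inn=e^{2i\Theta}\big(BU(1-e^{2i\eta s})+O(\eta)\big)$. The quantities $U$, $\dd t/\dd s$ and $\Theta(s)-\Theta(-\pi/\eta)$ differ by $O(\mu^4)$ from their values for $V_1=0$ and $J=J_0$. These values do not depend on $v$, and tend uniformly to $1$, $1$ and $0$. Hence $\eta^2q_\nu=\eta^2\bar q(\nu)+O(\mu^4)$ with $\eta^2\bar q=2\pi B+o(1)$. The bounds on the derivatives follow again from Cauchy's inequalities.
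\end{proof}

\subsection{Hyperbolic sets of the return map}

We use the following theorem. Recall that a basic set is a compact, transitive, locally maximal hyperbolic set.

\begin{theo}[Gorodetski \cite{Gor}]\label{theoGor}
Let $f_\nu$ be a $C^\infty$ family of area preserving surface diffeomorphisms which, at $\nu=\nu_*$, unfolds generically a quadratic homoclinic tangency of a hyperbolic fixed point. For every $\eps>0$ there are parameters $\nu$, arbitrarily close to $\nu_*$, for which $f_\nu$ has a basic set that contains the continuation of this fixed point and has Hausdorff dimension greater than $2-\eps$.
\end{theo}

This result is local: the basic sets are built near the fixed point and the orbit of tangency. We apply it to maps defined on $\mathcal O$.

The parameter $\nu$ being fixed, we associate to an orbit segment $\mathbf v=(v_0,\dots,v_{n-1})$ of $F_\nu$ the integral of $Q_\inn$ along it, starting from $\Theta=0$:
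\begin{equation*}
\cQ(\mathbf v)=\sum_{j<n}q_\nu(v_j)e^{2i\Theta_j},\qquad\Theta_j=\sum_{l<j}\varphi_\nu(v_l).
\end{equation*}

\begin{prop}\label{propHyp}
There exists $b_0>0$ such that for every $b\in(0,b_0)$ and every $d<1$, one can find $\nu_0$ for which $F_{\nu_0}$ has two basic sets $\Lambda_0$ and $\Lambda_1$, with a common fixed point, such that:
\begin{enumerate}
\item[(i)] $\Lambda_1$ carries an ergodic measure whose entropy $h_1$ and positive Lyapunov exponent $\chi_1$ satisfy $h_1>d\chi_1$;
\item[(ii)] $\Lambda_0$ contains a fixed point $P$ with $0<|\varphi_{\nu_0}(P)|\le1/100$;
\item[(iii)] $\cQ$ is unbounded on the set of orbit segments of $\Lambda_0$.
\end{enumerate}
\end{prop}
The threshold $b_0$ does not depend on $d$. This is what will give full dimension for fixed masses.

\begin{proof}
Both conclusions of Lemma \ref{lemmeStandard} are stable under $C^3$ perturbations of the family, and $K'(\nu)\ne0$. So for small $b$, and $\nu$ in a fixed neighborhood of $\nu_1$, the map $F_\nu$ has a horseshoe $\Lambda_0$ coded by $\{0,\pi\}^\Z$. Its hyperbolicity constants are uniform, and its fixed points $P_0$ and $P_\pi$ are close to $(0,0)$ and $(\pi,0)$. Moreover the family unfolds generically a quadratic homoclinic tangency of $P_0$ at a parameter close to $\nu_1$.

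Theorem \ref{theoGor} gives $\nu_0$ and $\Lambda_1\ni P_0$ with $\dim_H\Lambda_1>1+d$. By \cite{MM}, this dimension is the sum of a stable dimension, which is at most $1$, and of an unstable dimension, which is the maximum of $h_1/\chi_1$ over the ergodic measures. This proves (i).

For $\omega\in\{0,\pi\}$, let $\varphi_\omega$ and $q_\omega$ be the values of $\varphi_{\nu_0}$ and $q_{\nu_0}$ at $P_\omega$. By Proposition \ref{propReturn}, $\varphi_\omega=o(1)$ and $|\varphi_0-\varphi_\pi|\asymp\mu^4$. This proves (ii).

If some $\varphi_\omega$ vanishes, then (iii) is clear since $q_\omega\ne0$. Otherwise let $p_\omega=q_\omega/(1-e^{2i\varphi_\omega})$ and $p=\max|p_\omega|$. We have $|p_\omega|/|\bar q|\to\infty$ as $b\to0$, and
\begin{equation*}
\bar q\Big(\frac1{p_0}-\frac1{p_\pi}\Big)=e^{2i\varphi_\pi}-e^{2i\varphi_0}+o(\mu^4).
\end{equation*}
It follows that
\begin{equation}\label{centers}
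\frac{|p_0-p_\pi|}{\mu^4p}\longrightarrow\infty\quad\text{as }b\to0 .
\end{equation}
Let $(v_n)$ be the orbit with itinerary $(\omega_n)$, and set $\cQ_n=\cQ(v_0,\dots,v_{n-1})+p_{\omega_n}e^{2i\Theta_n}$. The distance from $v_n$ to $P_{\omega_n}$ is at most $Ce^{-cd_n}$, where $d_n$ is the distance from $n$ to the nearest change of symbol. The Lipschitz constants of $\varphi_{\nu_0}$ and $q_{\nu_0}/\bar q$ are $O(\mu^4)$. By the definition of $p_\omega$,
\begin{equation*}
\cQ_{n+1}-\cQ_n=(p_{\omega_{n+1}}-p_{\omega_n})e^{2i\Theta_{n+1}}+O(\mu^4p\,e^{-cd_n}).
\end{equation*}
The errors add up to $O(\mu^4p)$ per change of symbol.

We choose the times of these changes one after the other. While the symbol $\omega$ is kept, $\Theta_n$ advances by small steps that tend to $\varphi_\omega\ne0$. So we can wait until a change of symbol would make the first term above point within an angle $1/10$ of the positive real axis. Modifying the itinerary from that time on only moves the earlier angles by $O(\mu^4)$. By \eqref{centers}, each change then contributes at least $|p_0-p_\pi|/2$ to $\re\cQ_n$, errors included. This proves (iii).
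\end{proof}

\section{Six vortices in a domain}\label{secSix}

\subsection{The outer vortices}

Let $z_0$ be the center of the four inner vortices and $a_0=A+b$ their total mass. We complete the Jacobi coordinates with $\zeta_4=z_5-z_0$, and with the vector $\zeta_5$ from the center of the first five vortices to $z_6$. Let $\cH_\out$, $L_\out$ and $Q_\out$ be the quantities attached to the three vortices $z_0,z_5,z_6$. We set
\begin{equation*}
\kappa_\out=a_0(a_5+a_6)+a_5a_6,\qquad S=\frac{a_5}{(z_5-z_0)^2}+\frac{a_6}{(z_6-z_0)^2}.
\end{equation*}
We measure the size $D$ of the triple by $\cH_\out=E_\out+\kappa_\out\ln D^2$, with a constant $E_\out$ fixed below. We also put $\ell=L_\out/D^2$ and $\dd\hat t=\dd t/D^2$.

\begin{lemme}\label{lemmeOuter}
Let $\delta>0$ be small, and let $(a_0,a_5,a_6)$ be close enough to $(2,4\delta,-\delta)$. Then $(D,\ell,\arg\zeta_4,\arg\zeta_5)$, with $|\ell|$ small, are coordinates on an open set of collision-free configurations that is invariant under the flow of $\cH_\out$. On this set there is a smooth function $\cF$, homogeneous of degree $4$, with $\{\cF,\cH_\out\}=Q_\out$. Moreover, for every $\Sigma\in\C^*$, the functions
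\begin{equation*}
g_0=2iD^2S,\qquad g_1=\frac{D^4}{\kappa_\out}\{S,\cH_\out\},\qquad g_2=2\Sigma+\{2\re(\Sigma\cF),S\},
\end{equation*}
which are homogeneous of degree $0$, are linearly independent over $\R$ along every arc of orbit with $\ell=0$ and $0\le\hat t\le1$.
\end{lemme}
\begin{proof}
These conditions are open, so we may take the masses $(2,4\delta,-\delta)$. Divide the actions and $\cH_\out$ by $\delta$, which does not change the equations. As $\delta\to0$, near $|\zeta_5|=2|\zeta_4|$, we have with all derivatives
\begin{equation*}
\cH_\out/\delta\to8\ln|\zeta_4|^2-2\ln|\zeta_5|^2,\qquad L_\out/\delta\to4|\zeta_4|^2-|\zeta_5|^2 .
\end{equation*}
In the limit, on $L_\out=0$, the vectors $\zeta_4$ and $\zeta_5$ turn on circles with angular velocities $4\Omega_*$ and $\Omega_*$, where $\Omega_*=2/|\zeta_5|^2$. These velocities differ, so the implicit function theorem expresses $(J_4,J_5)$ in terms of $\cH_\out$, $L_\out$ and $\arg\zeta_4-\arg\zeta_5$ for small $\delta$. This gives the coordinates. We choose $E_\out$ such that $D/|\zeta_4|\to1$ on $\ell=0$.

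The angle $\arg\zeta_4-\arg\zeta_5$ is increasing. After the time $T_*$ in which it gains $2\pi$, the configuration has been rotated by an angle $\Theta_*$ close to $2\pi/3$. Both $T_*$ and $\Theta_*$ are first integrals. Hence
\begin{equation*}
\cF=\frac1{e^{2i\Theta_*}-1}\int_0^{T_*}Q_\out(t)\,\dd t
\end{equation*}
satisfies $\{\cF,\cH_\out\}=Q_\out$.

For $D=1$, both $\cF$ and $S$ are $O(\delta)$ in $C^1$, and the bracket carries a factor $1/\delta$. So $g_2=2\Sigma+O(\delta|\Sigma|)$. The functions $g_0/\delta$, $\kappa_\out g_1/\delta$ and $g_2/|\Sigma|$ therefore converge to
\begin{equation*}
2i\big(4\zeta_4^{-2}-\zeta_5^{-2}\big),\qquad-2i\Omega_*\big(16\zeta_4^{-2}-\zeta_5^{-2}\big),\qquad2\Sigma/|\Sigma| .
\end{equation*}
Along a limit orbit, $\zeta_4^{-2}$, $\zeta_5^{-2}$ and $1$ are exponentials with three distinct frequencies. So the limits are linearly independent. By compactness in the initial angles and in $\arg\Sigma$, independence persists for small $\delta$.
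\end{proof}

\subsection{Choice of the masses}

Fix $\delta$ as in Lemma \ref{lemmeOuter}, with $\delta<1/10$. We take $(a_1,a_2,B,a_5,a_6)$ in a small neighborhood of $(1,1,1+5\delta,4\delta,-\delta)$, and then $b>0$ small. The parameters $(B,b)$ are local coordinates for $(a_3,a_4)$, so this defines an open set $\mathcal A\subset\R^6$. On this set, Propositions \ref{propReturn} and \ref{propHyp} and Lemma \ref{lemmeOuter} apply. Moreover $\kappa_\inn$ is close to $-5\delta$ and $\kappa_\out$ is close to $6\delta-4\delta^2$. Thus
\begin{equation}\label{beta}
\frac{\kappa_\out}{|\kappa_\inn|}=1+\frac\beta2\qquad\text{with }0<\beta<1 .
\end{equation}
The masses, the domain and the circulations are fixed from now on, and constants may depend on them.

\subsection{The exterior strain}

In \eqref{PV}, the first six vortices move as in the plane, with an additional velocity $\overline{f(z_j;X)}$ due to $\Psi$ and to the other vortices. This velocity derives from a harmonic stream function, so $f$ is holomorphic in its first variable near the six vortices. It is smooth in $X$, even when these six coincide. Let $y=(z_c,z_7,\dots,z_N)$, where $z_c$ is their center. We denote by $\Sigma(y)$ the value of $\partial_zf(z_c;X)$ when $z_1=\dots=z_6=z_c$.

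\begin{lemme}\label{lemmeStrain}
There is a configuration $y_*$ of distinct points of $\Omega$ with $\Sigma(y_*)\ne0$.
\end{lemme}
\begin{proof}
If $N\ge7$, the seventh vortex contributes $ia_7(z_c-z_7)^{-2}$ to $\Sigma$. The other terms stay bounded as $z_7\to z_c$, which settles this case.

If $N=6$, then $\Omega$ is bounded. Let $x$ approach a boundary point along the normal $n$, at distance $\eps$. The domain lies between an interior tangent disk and the complement of an exterior one. Comparing the three Green's functions gives
\begin{equation*}
\gamma_\Omega(x+\eps\xi,x)+\frac{\ln\eps}{2\pi}\longrightarrow-\frac1{2\pi}\ln|\xi-2n|
\end{equation*}
locally uniformly in $|\xi|<1$. The functions $w_l(x+\eps\xi)$ converge to constants, and their coefficients in $\Psi$ are bounded. All these functions are harmonic in $\xi$, so their derivatives converge too. The total mass is not zero, hence $\eps^2|\Sigma(x)|$ has a positive limit.
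\end{proof}

\subsection{Equations for the slow variables}

We measure the size $r$ of the inner cluster by $\cH_\inn=E_\inn+\kappa_\inn\ln r^2$, and we set
\begin{equation*}
\nu=L_\inn/r^2,\qquad k=r^2/D^2 .
\end{equation*}
Once divided by $r$, the inner configuration has energy $E_\inn$ and moment of inertia $\nu$. So $(v,\Theta,\nu,r)$ are coordinates on the section $\psi=\pi$.

We will work in the following regime. The inner configuration divided by $r$ stays close to one of the arcs of orbit of Proposition \ref{propReturn}, $|\ell|$ and $|y-y_*|$ are small, and
\begin{equation}\label{regime}
\tfrac14D^\beta\le k\le4D^\beta .
\end{equation}
From now on, $O(\cdot)$ and $o(\cdot)$ refer to the limit $D\to0$.

For the six vortices we have $L=L_\inn+L_\out$ and $Q=Q_\inn+Q_\out$. By \eqref{multipole},
\begin{equation}\label{energySix}
\cH=\cH_\inn+\cH_\out-\re(SQ_\inn)+O(k^{3/2}),\qquad SQ_\inn=O(k).
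\end{equation}
We introduce the corrected moment of inertia $\tilde L=L-2\re(\Sigma(y)\cF)$, and we take $\Sigma=\Sigma(y)$ in $g_2$.

\begin{lemme}\label{lemmeBalance}
In this regime, $\dot\cH=O(1)$, $\dot y=O(1)$, $\dot L=O(D^2)$ and
\begin{align*}
\der{L_\inn}t&=D^{-2}\re(g_0Q_\inn)+o(k),\\
\der{\ln D^2}t&=D^{-4}\re(g_1Q_\inn)+o(kD^{-2}),\\
\der{\tilde L}t&=\re(g_2Q_\inn)+o(kD^2).
\end{align*}
\end{lemme}
\begin{proof}
The field $f$ is Lipschitz, so it contributes $O(|z_j-z_l|)$ to the derivative of each difference $z_j-z_l$. It thus contributes $O(1)$ to the derivatives of $\cH$ and $\cH_\out$, $O(r^2)$ to that of $L_\inn$, and $O(D^4)$ to that of $\cF$. The bound on $\dot y$ is clear. Since $\sum_{j\le6}a_j(z_j-z_c)=0$,
\begin{equation*}
\dot L=2\re\sum_{j\le6}a_j(z_j-z_c)f(z_j;X)=2\re(\Sigma Q)+O(D^3).
\end{equation*}

The remaining terms are brackets with \eqref{energySix}. First, $\{L_\inn,\cH\}=-\partial_\Theta\cH$, and $\partial_\Theta Q_\inn=2iQ_\inn$. This gives the first formula, with an error $O(k^{3/2}+r^2)$. Next,
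\begin{equation*}
\{\cH_\out,\cH\}=\re\big(\{S,\cH_\out\}Q_\inn\big)+O(k^{3/2}D^{-2}).
\end{equation*}
This gives the second formula, with an error $O(k^{3/2}D^{-2}+1)$. Finally,
\begin{equation*}
\der{}t\,2\re(\Sigma\cF)=2\re(\Sigma Q_\out)-\re\big(\{2\re(\Sigma\cF),S\}Q_\inn\big)+O(k^{3/2}D^2+D^4).
\end{equation*}
Subtracting this from $\dot L$ gives the third formula, with an error $O(k^{3/2}D^2+D^3)$. All the errors have the announced size because $D=o(k)$, by \eqref{beta} and \eqref{regime}.
\end{proof}

It is convenient to add three unknowns $\hat t$, $\Pi\in\C$ and $Y$ to the system, with
\begin{equation*}
\der{\hat t}t=\frac1{D^2},\qquad\der\Pi t=\frac{Q_\inn}{r^2D^2},\qquad\der Yt=\frac{\dot L}{D^4}-2Y\der{\ln D^2}t .
\end{equation*}
On the solutions that we consider, $Y=L/D^4$. Treating it as an independent variable will allow us to bound its variations along curves. We set
\begin{equation*}
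\tilde Y=Y-\frac{2\re(\Sigma\cF)}{D^4},\qquad Z=(\nu,\ln r,\ln D,\ell,\arg\zeta_4,\arg\zeta_5,y,\hat t,\Pi,Y).
\end{equation*}
We add the condition $|\tilde Y|\le2$ to the regime. It makes $\ell=YD^2-\nu k$ automatically small.

\begin{lemme}\label{lemmeFull}
For small $D$, the return map of the full system to the section $\psi=\pi$ is well defined, and is
\begin{equation*}
(v,\Theta,Z)\mapsto\big(F_\nu(v),\ \Theta+\varphi_\nu(v),\ Z\big)+O(k),
\end{equation*}
where the remainder is $O(k)$ in $C^1$. The increment of $\Pi$ is $k(q_\nu(v)e^{2i\Theta}+o(1))$, and that of $\hat t$ is $\asymp k$.
\end{lemme}
\begin{proof}
Divide the inner Jacobi vectors by $r$, and time by $r^2$. By \eqref{energySix}, the outer vortices perturb the inner equations by $O(k)$. The field $f$ perturbs them by $O(r^2)=o(k)$. In this unit of time, all the components of $Z$ have velocity $O(k)$. Each of these terms is a power of $r$ and $D$ times a smooth function of the normalized configurations and of $r/D$, $D$, $y$ and $Y$. So its derivatives in our coordinates obey the same bound. The unperturbed arcs form a relatively compact, collision-free family, transverse to the section. The lemma follows from the smooth dependence of solutions on the vector field.
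\end{proof}

\section{Completion of the proof of Theorem \ref{main}}\label{secEnd}

We fix $d<1$, and we take $\nu_0$, $\Lambda_0$, $\Lambda_1$ and $P$ from Proposition \ref{propHyp}. We write $F$, $\varphi$ and $q$ for the maps at $\nu=\nu_0$. We also fix a small $\eps>0$ such that
\begin{equation}\label{choiceEps}
h_1-\eps>d(\chi_1+2\eps).
\end{equation}

\subsection{Construction of unstable curves}

The set $\Lambda=\Lambda_0\cup\Lambda_1$ is hyperbolic. We choose unit vectors $e^u(v)$ and $e^s(v)$ along its invariant directions, for an adapted metric. Then $DF(v)$ expands $e^u$ by a factor $\lambda^u(v)\ge\lambda_0>1$, and contracts $e^s$ by a factor at most $1/\lambda_0$. The \emph{box} at $v\in\Lambda$ is the set of points $v+\xi e^u+\xi'e^s$ with $|\xi|,|\xi'|\le\rho$. A \emph{curve at $v$} is a $C^1$ map
\begin{equation*}
\xi\in[-\rho,\rho]\mapsto\big(v+\xi e^u(v)+\Xi(\xi)e^s(v),\ \Theta(\xi),\ Z(\xi)\big),
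\end{equation*}
with values in the regime of Section \ref{secSix}, such that
\begin{equation*}
|\Xi|\le\rho,\qquad|\Xi'|\le\eps,\qquad|\Theta'|\le C_0,\qquad|Z'|\le C_1k .
\end{equation*}

\begin{lemme}\label{lemmeGraph}
One can choose $C_0$ and $C_1$ so that for every small $\rho$ there is $\rho'>0$ with the following property, when $|\nu-\nu_0|$ and $D$ are small enough. Let $v,v'\in\Lambda$ with $|v'-F(v)|\le\rho'$. Any curve at $v$ has a sub-arc, contained in $|\xi|\le(1-c)\rho$, which the return map sends onto a curve at $v'$, provided the image remains in the regime. On this sub-arc, the derivative of the new parameter with respect to the old one lies between $\lambda_0^{1/2}$ and $e^\eps\lambda^u(v)$ in absolute value.
\end{lemme}
\begin{proof}
This is the usual graph transform. By Lemma \ref{lemmeFull} and the continuity of the invariant directions, in the charts at $v$ and $v'$ the first component of the return map is as close as we wish to the diagonal linear map $DF(v)$. This holds in $C^1$ along the curve, and in $C^0$ relative to $\rho$. The assertions on $\xi$ and $\Xi$ follow. The new values of $|\Theta'|$ and $|Z'|$ are at most $\lambda_0^{-1/2}(C_0+C)$ and $\lambda_0^{-1/2}(C_1+C(1+C_0))k$. As $k$ only changes by a factor $1+O(k)$, it suffices to take first $C_0$ and then $C_1$ large.
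\end{proof}

A \emph{chain} is a finite sequence of points of $\Lambda$ with $|v_{j+1}-F(v_j)|\le\rho'$. By Lemma \ref{lemmeGraph}, a curve at the first point of a chain has a sub-arc that follows the chain from box to box, and is sent onto a curve at its last point.

\subsection{Construction of the blocks}

The next lemma shows that we can push $\Pi$ in any direction while keeping almost all the entropy.

\begin{lemme}\label{lemmeBlock}
There exist $\rho,\varrho_0,c,C_2>0$, an integer $\mathsf m\ge2$ and a number $\mathsf M$ with $\mathsf m>\mathsf M^d$, such that the following holds when $|\nu-\nu_0|\le\varrho_0$ and $D$ is small, as long as the orbits remain in the regime. For every curve at $P$ and every unit vector $\mathbf d\in\C$, there are $\mathsf m$ parameter intervals, at mutual distances at least $c/\mathsf M$, such that:
\begin{enumerate}
\item[(i)] each of them is sent onto a curve at $P$ by an iterate of the return map, which expands the parameter by at most $\mathsf M$;
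\item[(ii)] along the corresponding orbits, the increments of $\Pi$ and $\hat t$ satisfy
\begin{equation*}
\re(\bar{\mathbf d}\,\Delta\Pi)\ge2k,\qquad k/C_2\le\Delta\hat t\le C_2k,
\end{equation*}
and $\Pi$ has total variation at most $C_2k$.
\end{enumerate}
\end{lemme}
We call these new curves the \emph{children} of the first one. The passage from a curve to a child is a \emph{block}.

\begin{proof}
\emph{Step 1: free segments.} By Birkhoff's theorem and Katok's entropy formula \cite{Katok}, there is $\rho_1>0$ such that, for all large $n$, the set $\Lambda_1$ contains at least $e^{n(h_1-\eps)}$ orbit segments of length $n$ with
\begin{equation*}
\prod_{j<n}\lambda^u(v_j)\le e^{n(\chi_1+\eps)},
\end{equation*}
any two of which are at distance at least $\rho_1$ at some time. We call them \emph{free segments}. We take $\rho$ so small that the boxes have diameter less than $\rho_1/4$.

\emph{Step 2: effect of shadowing on $\cQ$.} Let $\mathbf v$ be an orbit segment of $\Lambda$, of any length $n$. Let $\tilde{\mathbf v}$ be an orbit segment of $F$ that stays in the doubled boxes of $\mathbf v$. By hyperbolicity, $|\tilde v_j-v_j|\le C\rho(e^{-cj}+e^{-c(n-j)})$. So there is $\vartheta=O(\rho)$ such that the two sequences of angles satisfy
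\begin{equation*}
|\tilde\Theta_j-\Theta_j-\vartheta|\le C\rho\,(e^{-cj}+e^{-c(n-j)}).
\end{equation*}
Summing over $j$, we obtain
\begin{equation}\label{shadow}
\tilde\Theta_n-\Theta_n=O(\rho),\qquad\cQ(\tilde{\mathbf v})=e^{2i\vartheta}\cQ(\mathbf v)+O(\rho),
\end{equation}
with constants independent of $n$. We now fix $\rho$ so small that these errors, as well as $C_0\rho$, are less than $10^{-4}$. This fixes $\rho'$.

\emph{Step 3: the chains.} The sets $\Lambda_0$ and $\Lambda_1$ are transitive and share a point. By compactness, there is a finite family of chains, each made of at most two orbit segments, such that any point of $\Lambda$ can be joined to any other by one of them. We call them \emph{connectors}. Let $j_0=\pi/|\varphi(P)|+1$. Let $R_0\ge1$ be a bound for the sum of $|q|$ over three connectors and $j_0$ copies of $P$. By Proposition \ref{propHyp}(iii), we can fix a segment $\mathbf w$ of $\Lambda_0$ with $|\cQ(\mathbf w)|\ge10^4R_0$. None of these objects depends on $n$.

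Suppose first that at least half of the free segments $\mathbf v$ satisfy $|\cQ(\mathbf v)|\ge100R_0$. We use the chains
\begin{equation*}
P,\dots,P,\ \text{connector},\ \mathbf v,\ \text{connector},\ P ,
\end{equation*}
and we call $\mathbf v$ the dominant segment. By the pigeonhole principle, at the cost of a constant factor in their number, we can assume that all the $\cQ(\mathbf v)$ lie in a sector of opening $1/10$.

Otherwise, at least half of the free segments satisfy $|\cQ(\mathbf v)|<100R_0$. We then use the chains
\begin{equation*}
P,\dots,P,\ \text{connector},\ \mathbf w,\ \text{connector},\ \mathbf v,\ \text{connector},\ P ,
\end{equation*}
and the dominant segment is $\mathbf w$.

In both cases, losing another constant factor, we can assume that the connectors are the same for all the chains. We are left with $\mathsf m\ge ce^{n(h_1-\eps)}$ chains. Along each of them, the product of the factors $e^\eps\lambda^u$ is at most $\mathsf M=Ce^{n(\chi_1+2\eps)}$. By \eqref{choiceEps}, we can fix $n$ such that $\mathsf m>\mathsf M^d$. Lemma \ref{lemmeGraph} now gives (i).

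\emph{Step 4: the direction.} It remains to choose the number of initial copies of $P$. Each copy rotates the later contributions to $\int Q_\inn\,\dd t$ by the angle $2\varphi(P)$, which is not zero and is at most $1/50$ in absolute value. With at most $j_0$ copies, we can therefore make the contribution of the dominant segment point within an angle $1/5$ of $\mathbf d$. The same number of copies works for all the chains.

Each chain consists of at most ten orbit segments, and $\Theta$ varies by at most $2C_0\rho$ along the initial curve. So \eqref{shadow} shows that, for the unperturbed map, all the orbits following these chains satisfy $\re(\bar{\mathbf d}\int Q_\inn\,\dd t)\ge10$, with $r=1$. Only finitely many chains are involved. By Lemma \ref{lemmeFull}, assertion (ii) follows when $\varrho_0$ and $D$ are small.

\emph{Step 5: separation.} Two different chains visit disjoint boxes at some time $j$, before their end. Consider the interval of parameters that follow the first chain up to time $j$. It does not meet the interval of the second child. By Lemma \ref{lemmeGraph}, the interval of the first child lies inside it, at distance at least $c\rho/\mathsf M$ from its endpoints. This proves the lemma.
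\end{proof}

\subsection{Control of the slow variables}

Iterating Lemma \ref{lemmeBlock} produces a tree of curves, and we are free to choose $\mathbf d$ for each of them. We use this freedom to shrink the configuration. Let $\varrho>0$ be small, to be fixed in the next proof. We call a curve at $P$ \emph{good} if, at all its points,
\begin{equation*}
|\nu-\nu_0|\le\varrho,\qquad|\tilde Y|\le1 .
\end{equation*}

\begin{prop}\label{propCycle}
Consider a good curve on which $D$ and $|y-y_*|$ are small enough and $\frac13\le k/D^\beta\le3$. The directions $\mathbf d$ can be chosen so that every branch of the tree reaches another good curve after finitely many blocks. Along each orbit, the regime is respected, $r$ and $D$ only vary by a factor $1+O(k)$, and the total increments are
\begin{equation*}
\Delta t=D^2(1+o(1)),\qquad\Delta\ln D^2=-k\Big(\frac\varrho4+o(1)\Big).
\end{equation*}
\end{prop}
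We call this passage a \emph{cycle}.

\begin{proof}
We reset $\hat t$ and $\Pi$ to $0$ on the initial curve. A branch is stopped at the first curve whose midpoint satisfies $\hat t\ge1$. Since $Z$ varies by $O(k)$ on any curve and during any block, the cycle ends at $\hat t=1+O(k)$ for all orbits.

\emph{Step 1: a priori bounds.} We argue as long as $|\nu-\nu_0|\le\varrho_0$ and the regime holds. By Lemma \ref{lemmeBalance}, $\ln D$ and $\tilde Y$ vary by $O(k)$ during the cycle, while $\cH$ and $y$ vary by $O(D^2)$. By \eqref{energySix}, $\ln r$ also varies by $O(k)$. So only the condition on $\nu$ remains to be checked. The variables $\ell$, $\arg\zeta_4$ and $\arg\zeta_5$ stay within $o(1)$ of the orbit of $\cH_\out$ with $\ell=0$ that starts from the angles of the midpoint of the initial curve. Let $g_j(\hat t)$ be the functions of Lemma \ref{lemmeOuter} along this orbit, with $\Sigma$ frozen at that midpoint.

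Since $Q_\inn\,\dd t=r^2D^2\,\dd\Pi$ and $\Pi$ has total variation $O(1)$, Lemma \ref{lemmeBalance} gives, up to any time in the cycle,
\begin{equation}\label{increments}
\begin{gathered}
\Delta\nu=\int\re(g_0\,\dd\Pi)+o(1),\qquad\frac{\Delta\ln D^2}{k}=\int\re(g_1\,\dd\Pi)+o(1),\\
\frac{\Delta\tilde L}{kD^4}=\int\re(g_2\,\dd\Pi)+o(1).
\end{gathered}
\end{equation}

\emph{Step 2: a reference path.} Using the values at the midpoint of the initial curve, we set
\begin{equation*}
\upsilon_0=\nu_0-\nu,\qquad\upsilon_1=-\varrho/4,\qquad\upsilon_2=-\varrho\operatorname{sign}\tilde Y .
\end{equation*}
By Lemmas \ref{lemmeOuter} and \ref{lemmeStrain} and by compactness, the Gram matrix $\int_0^1\re(g_j\bar g_l)\,\dd\hat t$ has a uniformly bounded inverse. So there is a path $\Pi^*(\hat t)$, starting from $0$, whose derivative is a real combination of the $\bar g_l$, such that
\begin{equation*}
\int_0^1\re(g_j\,\dd\Pi^*)=\upsilon_j\quad(j=0,1,2),\qquad\Big|\der{\Pi^*}{\hat t}\Big|\le C\varrho .
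\end{equation*}
We take $\varrho$ so small that $C\varrho\le1/(2C_2)$.

\emph{Step 3: tracking.} Let $\mathcal E=\Pi-\Pi^*(\hat t)$. For each curve of the tree, we take for $\mathbf d$ the direction of $-\mathcal E$ at its midpoint, or any direction if this value is zero. By Lemma \ref{lemmeBlock}, during the next block
\begin{equation*}
\re(\bar{\mathbf d}\,\Delta\mathcal E)\ge k/2,\qquad|\Delta\mathcal E|\le Ck .
\end{equation*}
Follow one orbit. At the start of a block, its value of $\mathcal E$ differs by $O(k)$ from the value at the midpoint. If $|\mathcal E|\ge C_3k$ with $C_3$ large, then $\mathbf d$ is so close to $-\mathcal E/|\mathcal E|$ that $\re(\bar{\mathcal E}\Delta\mathcal E)\le-k|\mathcal E|/4$. Hence
\begin{equation*}
|\mathcal E+\Delta\mathcal E|^2\le|\mathcal E|^2-\frac k2|\mathcal E|+C^2k^2\le|\mathcal E|^2 .
\end{equation*}
It follows that $\mathcal E=O(k)$ during the whole cycle.

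\emph{Step 4: conclusion.} The functions $g_j$ are $C^1$, so an integration by parts allows us to replace $\Pi$ by $\Pi^*$ in \eqref{increments}. In particular $|\nu-\nu_0|\le C\varrho+o(1)$ at all times. This is less than $\varrho_0$ if $\varrho$ is small, which closes the argument of Step 1.

At the end of the cycle we have $\nu=\nu_0+o(1)$, and $\Delta\ln D^2$ has the announced value. Since $\tilde Y=\tilde L/D^4$,
\begin{equation*}
\Delta\tilde Y=k\Big(\upsilon_2+\frac\varrho2\tilde Y+o(1)\Big).
\end{equation*}
If $\frac12\le|\tilde Y|\le1$ at the initial point of the orbit, then $\tilde Y$ has the same sign there as at the midpoint, and $|\tilde Y|$ decreases. If $|\tilde Y|\le\frac12$, it remains less than $1$. So the final curve is good.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}

Let $D_0$ and $\varrho_1$ be small. Let $\mathcal Z$ be the set of values of $(\nu,r,D,\ell,\arg\zeta_4,\arg\zeta_5,y)$ such that
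\begin{equation*}
\frac{D_0}2<D<D_0,\quad\frac12<\frac k{D^\beta}<2,\quad|\nu-\nu_0|<\varrho,\quad|\tilde L|<D^4,\quad|y-y_*|<\varrho_1 .
\end{equation*}
This set is open. It is not empty, since the condition on $\tilde L$ can be met by adjusting $\ell$, which is then $O(k)$. Fix a point of $\mathcal Z$, an angle $\Theta$ and a constant $\Xi\in(-\rho,\rho)$. Letting only $\xi$ vary, we get a good curve at $P$. We apply Proposition \ref{propCycle} to it repeatedly.

Let us check that this can go on forever. Along an orbit, each cycle lasts $D^2(1+o(1))$, and decreases $D^{2-\beta}$ by at least $cD^{2-\beta}k\ge cD^2$. So the total time spent is at most $CD_0^{2-\beta}$. By Lemma \ref{lemmeBalance}, $y$ and $\cH$ vary by at most $CD_0^{2-\beta}$. By \eqref{energySix}, the quantity $\kappa_\inn\ln r^2+\kappa_\out\ln D^2$ then varies by an amount that tends to zero with $D_0$. In view of \eqref{beta}, this quantity equals $\kappa_\inn\ln(k/D^\beta)$. Therefore $\frac13\le k/D^\beta\le3$ at the start of every cycle, and the hypotheses of Proposition \ref{propCycle} are reproduced.

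We obtain an infinite tree. Let $\mathcal K\subset[-\rho,\rho]$ be the compact set of parameters whose orbit follows an infinite branch. For such an orbit, $D\to0$ and $r\to0$ in a total time at most $CD_0^{2-\beta}$, which is less than $T/2$ for small $D_0$. Since $\dot y$ is bounded, $y$ converges to a configuration close to $y_*$. So the initial point belongs to $\mathcal C_{T/2}$.

By Lemma \ref{lemmeBlock}, each parameter interval of generation $g-1$ contains $\mathsf m$ intervals of generation $g$, at mutual distances at least $c\mathsf M^{-g}$. The mass distribution principle \cite[Example 4.6]{Falconer} gives
\begin{equation*}
\dim_H\mathcal K\ge\frac{\ln\mathsf m}{\ln\mathsf M}>d .
\end{equation*}

The variables $\xi$, $\Xi$, $\Theta$ and those of $\mathcal Z$ are local coordinates on the section $\psi=\pi$, which is transverse to the flow. Adding a short backward time along the flow, we get a chart of an open subset of $\Gamma$ by a product $(-\rho,\rho)\times\mathcal V$, with $\mathcal V$ open in $\R^{2N-1}$. We have shown that every line $(-\rho,\rho)\times\{p\}$ meets $\mathcal C_T$ in a set of dimension greater than $d$. By Eilenberg's inequality \cite[2.10.25]{Federer}, a set whose $(2N-1+d)$-dimensional Hausdorff measure vanishes meets almost every such line in a set of vanishing $d$-dimensional measure. Hence
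\begin{equation*}
\dim_H\mathcal C_T\ge2N-1+d .
\end{equation*}
The masses do not depend on $d$, and $d<1$ is arbitrary. Thus $\dim_H\mathcal C_T=2N$, and Theorem \ref{main} is proved. \qed

\end{document}
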